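\documentclass{amsart}
\usepackage{amscd}
\usepackage{amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbO}{\mathbb{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\holim}{\operatorname*{holim}}
\newcommand{\tr}{\operatorname{tr}}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
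\newtheorem{ex}[equation]{Example}
\newtheorem{subremark}{Remark}[equation]

\begin{document}

\title{Negative $K$-theory and $NK$ groups of regular coherent rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A regular noetherian ring is $K$-regular and has no negative $K$-theory.
We show that both statements fail for regular coherent rings, even
commutative ones.

We construct a local domain $R$ of weak dimension two, over which every
finitely presented module has a finite free resolution, such that
$K_{-n}(R)\ne0$ for all $n\ge2$ and $NK_{-n}(R)\ne0$ for all $n\ge1$.
These ranges are the largest possible. The classes are detected by the
Hochschild homology of resolutions of singularities.
\end{abstract}
\maketitle

In the 1970s, Gersten \cite{Gersten} and Waldhausen \cite{Wald} extended
parts of the $K$-theory of regular noetherian rings to
\emph{regular coherent} rings. These are the rings over which every finitely
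presented module has a finite resolution by finitely generated projective
modules. Their work leaves the following question open:

\begin{center}
Is every regular coherent ring $R$ $K$-regular, with $K_n(R)=0$ for $n<0$?
\end{center}

\noindent
Here $K$-regular means that $K_n(R)=K_n(R[t_1,\dots,t_p])$ for all $n$ and
$p$. For noetherian rings the answer is yes, by theorems of Grothendieck,
Bass and Quillen \cite{Bass,Quillen}. The answer is still yes when all
polynomial rings over $R$ are coherent; see \cite{Gersten} and
\cite[\S3]{AGH}. However, Soublin \cite{Soublin} found that a polynomial
ring over a regular coherent ring need not be coherent.

Write $NK_n(R)=K_n(R[t])/K_n(R)$. What is known for an arbitrary regular
coherent ring is that
\begin{equation}\label{known}
K_{-1}(R)=0, \qquad NK_n(R)=0 \quad\text{for } n\ge0 ;
\end{equation}
see \cite{Wald,Swan,Schlichting,AGH,BL}. So the question becomes:

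\begin{center}
Must $K_{-n}(R)$ vanish for $n\ge2$, and $NK_{-n}(R)$ for $n\ge1$?
\end{center}

The first half of this is Schlichting's vanishing conjecture
\cite{Schlichting} for the abelian category of finitely presented
$R$-modules. Neeman \cite{Neeman} disproved that conjecture for general
abelian categories, starting from acyclic complexes of vector bundles on a
singular curve. Efimov \cite{Efimov} has since found sharp ranges for the
theorem of the heart. Those counterexamples are categorical, and we know of
no earlier one given by a commutative regular coherent ring. Kelly
\cite{Kelly} has constructed non-noetherian rings with unexpected negative
$K$-groups, but his concern is the bound by Krull dimension rather than
regularity.

Our main result is that every group not covered by \eqref{known} can be
nonzero, all for the same commutative ring.

\begin{thm}\label{main}
There is a countable commutative local domain $R$, containing $\Q$, with the
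following properties.
\begin{enumerate}
\item[a)] Every finitely presented $R$-module has a resolution of length at
most $2$ by finitely generated free modules. In particular, $R$ is regular
coherent.
\item[b)] $K_{-n}(R)\ne0$ for every $n\ge2$.
\item[c)] $NK_{-n}(R)\ne0$ for every $n\ge1$.
\end{enumerate}
\end{thm}

The ring $R$ has weak dimension $2$ and global dimension $3$, and neither
number can be lowered; see Proposition \ref{prop:dims}. Its behavior under
polynomial extension is as follows.

\begin{cor}\label{cor:poly}
Let $R$ be as in Theorem \ref{main}, and let $p\ge1$. Then
\[
K_n(R)\to K_n(R[t_1,\dots,t_p])
\]
is an isomorphism if and only if $n\ge p-1$. In particular, some finitely
generated projective $R[t_1,t_2]$-module is not stably free.
\end{cor}

Burklund and Levy \cite{BL} proved that this map is an isomorphism for
$n\ge p-1$ over any regular coherent ring, so their range is optimal.
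Corollary \ref{cor:poly} also shows that the Bass--Quillen conjecture does
not extend to regular coherent rings, although it does extend to Pr\"ufer
domains \cite{LS}. Table 1 displays the groups in low degrees.

\begin{table}[h]
{\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|}
\hline & $K_n(R)$ & $NK_n(R)$ & $N^2K_n(R)$ & $N^3K_n(R)$\\
\hline $n=1$ & $R^\times$ & $0$ & $0$ & $\ne0$\\
\hline $n=0$ & $\Z$ & $0$ & $\ne0$ & $\ne0$\\
\hline $n=-1$ & $0$ & $\ne0$ & $\ne0$ & $\ne0$\\
\hline $n\le-2$ & $\ne0$ & $\ne0$ & $\ne0$ & $\ne0$\\
\hline
\end{tabular}}
\smallskip
\caption{The groups $N^pK_n(R)$ for the ring of Theorem \ref{main}.}
\end{table}

The idea behind the proof comes from Corti\~nas, Haesemeyer, Walker and
Weibel \cite{CHWW}. They showed that the $NK$ groups of a commutative
$\Q$-algebra, noetherian or not, measure the difference between its
Hochschild homology and the $cdh$-fibrant version. In negative degrees only
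the latter contributes, and it is built from resolutions of singularities.
This turns nonvanishing into a problem about coherent cohomology. Such a
problem can be solved with a Reynolds operator, which has no counterpart in
$K$-theory.

Concretely, for a domain $A$ we let $\cH^q(A)$ be the direct limit of the
groups $H^q(S,\cO_S)$, where $S$ runs over resolutions of the finitely
generated subalgebras of $A$. This group detects classes in $NK_{-q}(A)$, by
\cite{CHWW}. A comparison of the same kind shows that it detects classes in
$K_{-q-1}(A)$ for $q\ge1$. Theorem \ref{main} is then deduced from the
following embedding theorem, which is proven in a stronger form as Theorem
\ref{thm:tower}.

\begin{thm}\label{embed}
Let $A$ be a normal domain of finite type over $\overline\Q$. Then $A$ is a
subring of a regular coherent domain $B$ of weak dimension at most $2$, such
that $A$ is an $A$-module summand of $B$ and $\cH^*(A)\to\cH^*(B)$ is
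injective.
\end{thm}

The ring $B$ is obtained by making the kernel of each matrix free, one matrix
at a time, using a frame bundle. Adjoining generic solutions in this way is
in the spirit of Hochster's modifications \cite{Hochster} and of generic free
resolutions \cite{Bruns}. The next example shows a typical step.

\begin{ex}\label{ex:HB}
Let $A=k[x,y,z]$. The kernel of the row $(x,y,z)$ is a vector bundle of rank
$2$ on $\A^3-\{0\}$. The ring of functions on its frame bundle is
$A'=k[N][u,u^{-1}]$, where $N$ is a generic $3\times2$ matrix and $x,y,z$ are
$u$ times its signed maximal minors. Over $A'$ the kernel is free, with the
columns of $N$ as a basis, and $A=(A')^{GL_2}$.
\end{ex}

The paper is arranged as follows. Section \ref{sec:H} defines the groups
$\cH^q(A)$, and Section \ref{sec:maps} relates them to $NK_*$ and $K_*$.
Section \ref{sec:hyp} supplies classes to be detected, coming from two
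families of hypersurfaces. In Section \ref{sec:inv} we show that $\cH^*$ of a
ring of invariants injects into $\cH^*$ of the ring, and in Section
\ref{sec:tower} we use this to prove Theorem \ref{embed}. Theorem \ref{main}
and its consequences occupy Section \ref{sec:R}.

\subsection*{Notation}
Rings are commutative, and are not assumed to be noetherian. We fix
$k=\overline\Q$, and unadorned tensor products of algebras and of cohomology
groups are over $k$. From now on a \emph{domain} is a $k$-algebra which is an
integral domain, and a \emph{variety} is an integral separated scheme of
finite type over $k$. A \emph{resolution} is a projective birational morphism
from a smooth variety.

We write $K$ for nonconnective $K$-theory \cite{TT} and $KH$ for homotopy
$K$-theory \cite{WeibelKH}. As in \cite{CHWW}, $H^q_\cdh(A,\cO)$ means the
direct limit of the groups $H^q_\cdh(\Spec A',\cO)$ over the finitely
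generated subalgebras $A'$ of $A$. We write $\bbO(X)$ for the
Eilenberg--Mac\,Lane spectrum of $R\Gamma(X,\cO_X)$, so that
$\pi_{-q}\bbO(X)=H^q(X,\cO_X)$.

\section{The groups $\cH^q(A)$}\label{sec:H}

We use two theorems of Hironaka \cite{Hironaka}: every variety has a
resolution, and $R\pi_*\cO_{S'}=\cO_S$ for every projective birational
morphism $\pi:S'\to S$ of smooth varieties.

\begin{defn}\label{def:H}
A \emph{model} of a domain $A$ is a pair $(A',S')$, consisting of a finitely
generated subalgebra $A'\subseteq A$ and a resolution $S'\to\Spec A'$. We
write $(A'',S'')\ge(A',S')$ if $A'\subseteq A''$ and the induced dominant
rational map from $S''$ to $S'$ is a morphism. Resolving closures of graphs
shows that the models form a directed system. We set
\[
\cH^q(A)=\varinjlim_{(A',S')}H^q(S',\cO_{S'}).
\]
\end{defn}

Under cup product, $\cH^*(A)$ is a graded-commutative $A$-algebra. It is
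functorial for injective homomorphisms of domains.

\begin{lem}\label{lem:H}
Let $A$ and $C$ be domains.
\begin{enumerate}
\item[a)] If $A$ is finitely generated, then $\cH^*(A)=H^*(S,\cO_S)$ for every
resolution $S$ of $\Spec A$.
\item[b)] $\cH^*$ commutes with directed unions.
\item[c)] $\cH^*(A\otimes C)=\cH^*(A)\otimes\cH^*(C)$.
\item[d)] $\cH^*(A_\fm)=\cH^*(A)_\fm$ for every maximal ideal $\fm$ of $A$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a) the models $(A,S)$ are cofinal, and the transition maps between them
are isomorphisms. Part (b) holds because each model of the union is a model
of one of its terms.

For (c), note that $A\otimes C$ is a domain, as $k$ is algebraically closed.
By (b) we may take $A$ and $C$ finitely generated. A product of resolutions
is a resolution of the product, so (a) and the K\"unneth formula apply.

For (d), write $A_\fm$ as the union of the rings $A'[1/s]$, with $A'$
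finitely generated and $s\in A'-\fm$. By (a),
$\cH^*(A'[1/s])=\cH^*(A')[1/s]$. Now use (b).
\end{proof}

\section{Detecting $NK_*$ and $K_*$}\label{sec:maps}

We need two results from \cite{CHWW}. Part (a) below is the Adams weight one
case of their Theorem 0.4, and part (b) is contained in their Theorem 0.1.
Both are natural in the ring and commute with filtered colimits, so no
finiteness hypothesis is required.

\begin{thm}[\cite{CHWW}]\label{thm:CHWW}
Let $A$ be a commutative $\Q$-algebra.
\begin{enumerate}
\item[a)] For $q\ge1$, the group $H^q_\cdh(A,\cO)\otimes_\Q t\Q[t]$ is a
direct summand of $NK_{-q}(A)$.
\item[b)] For $p\ge1$, we have $K_n(A)=K_n(A[t_1,\dots,t_p])$ if and only if
$NK_j(A)=0$ for all $j$ with $n-p<j\le n$.
\end{enumerate}
\end{thm}

If $S$ is smooth, then $H^q_\cdh(S,\cO)=H^q(S,\cO_S)$ by \cite[2.5]{CHW}.
Pulling back to the models of a domain $A$ therefore gives a natural map
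\begin{equation}\label{rho}
\rho: H^q_\cdh(A,\cO)\to\cH^q(A).
\end{equation}

To treat $K_*$ itself, we compare a ring with its resolutions directly. The
Chern character of \cite{CHSW} gives a morphism $K\to HH$ of presheaves of
spectra, the Dennis trace. Projecting to the weight zero Hodge component
$HH^{(0)}=\cO$, we get a morphism
\[
\tr:K\to\bbO .
\]
On $\pi_0$ of $\Spec k$ it is the unit map $\Z\to k$.

\begin{prop}\label{prop:sigma}
For each $n\ge2$ and each domain $A$, the trace induces a homomorphism
\[
\sigma:K_{-n}(A)\to\cH^{n-1}(A),
\]
natural for injective homomorphisms of domains.
\end{prop}

\begin{proof}
Fix a model $(A',S)$. For a presheaf of spectra $F$, let $\Phi F$ be the
homotopy fiber of $F(\Spec A')\to F(S)$.

Since $S$ is smooth and $1-n<0$, we have $K_{1-n}(S)=K_{-n}(S)=0$. Hence
$\pi_{-n}\Phi K\to K_{-n}(A')$ is an isomorphism. Since $\Spec A'$ is affine
and $n-1>0$, the boundary map $H^{n-1}(S,\cO_S)\to\pi_{-n}\Phi\bbO$ is also an
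isomorphism. We define $\sigma$ on this model as the composite
\[
K_{-n}(A')\cong\pi_{-n}\Phi K\xrightarrow{\ \tr\ }\pi_{-n}\Phi\bbO
\cong H^{n-1}(S,\cO_S).
\]
Each of these maps is natural in the model. As $K_{-n}$ commutes with
filtered colimits, we may pass to the limit.
\end{proof}

\begin{subremark}
For $n=1$ the group $K_0(S)$ intervenes, and the construction breaks down.
This is consistent with \eqref{known}.
\end{subremark}

\begin{cor}\label{cor:detect}
Let $A\subseteq B$ be domains, and let $q\ge1$. Suppose that
$\xi\in\cH^q(A)$ has nonzero image in $\cH^q(B)$.
\begin{enumerate}
\item[a)] If $\xi$ is in the image of $\rho$, then $NK_{-q}(B)\ne0$.
\item[b)] If $\xi$ is in the image of $\sigma$, then $K_{-q-1}(B)\ne0$.
\end{enumerate}
\end{cor}

\begin{proof}
By naturality, $\rho$ or $\sigma$ respectively is nonzero for $B$. This
gives (b) at once, and (a) by Theorem \ref{thm:CHWW}(a).
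\end{proof}

\section{Two families of hypersurfaces}\label{sec:hyp}

We next find normal varieties for which $\rho$ and $\sigma$ are nonzero.
Cones suffice for $\rho$.

\begin{prop}\label{prop:cone}
For $q\ge1$, let $V_q\subset\A^{q+2}$ be the cone over a smooth hypersurface
$X\subset\bbP^{q+1}$ of degree $q+3$. Then $V_q$ is a normal variety, and
$\rho:H^q_\cdh(V_q,\cO)\to\cH^q(k[V_q])$ is nonzero.
\end{prop}

\begin{proof}
The cone is an integral hypersurface of dimension at least $2$ with one
singular point, so it is normal. The blow-up $S$ of the vertex is a
resolution with exceptional divisor $X$, and
\[
H^q(S,\cO_S)=\bigoplus\nolimits_{m\ge0}H^q(X,\cO_X(m)).
\]
Restriction to $X$ is the projection onto the summand $m=0$. The
Mayer--Vietoris sequence of the blow-up \cite[12.1]{SV} contains the exact
sequence
\[
H^q_\cdh(V_q,\cO)\xrightarrow{\ \rho\ }H^q(S,\cO_S)\to H^q(X,\cO_X).
\]
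So the image of $\rho$ contains $H^q(X,\cO_X(1))$. This group is nonzero
because $\omega_X=\cO_X(1)$.
\end{proof}

For $\sigma$ we need a singularity whose exceptional divisor carries a
combinatorial cycle. For $n\ge2$, let $U_n\subset\A^{n+1}$ be defined by
\begin{equation}\label{Un}
x_0x_1\cdots x_n+x_0^{n+2}+\dots+x_n^{n+2}=0 .
\end{equation}
If $E=\bigcup E_i$ is a simple normal crossing divisor, we write
$E_I=\bigcap_{i\in I}E_i$ for $I\neq\emptyset$. The \emph{dual complex} of
$E$ has one simplex of dimension $|I|-1$ for each connected component of
each $E_I$.

\begin{lem}\label{lem:dual}
$U_n$ is a normal variety of dimension $n$, singular only at the origin $o$.
It has a resolution $S\to U_n$, an isomorphism away from $o$, whose reduced
fiber $E$ over $o$ is a simple normal crossing divisor with dual complex
$\Delta$ satisfying $H_{n-1}(\Delta,\Q)\ne0$.
\end{lem}

\begin{proof}
The polynomial in \eqref{Un} is a sum of two coprime forms of consecutive
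degrees, so it is irreducible. Put $P=x_0\cdots x_n$. At a singular point we
have $P+(n+2)x_i^{n+2}=0$ for all $i$. Substituting in \eqref{Un} gives
$P/(n+2)=0$, and then every $x_i$ is zero. Thus $o$ is the only singular
point, and $U_n$ is normal.

Let $Y$ be the blow-up of $o$. Its exceptional divisor $E'$ is the union of
the coordinate hyperplanes $H_0,\dots,H_n$ in $\bbP^n$. In the chart $x_0=t$,
$x_i=tu_i$, the equation of $Y$ is
\[
u_1\cdots u_n+t(1+u_1^{n+2}+\dots+u_n^{n+2})=0,
\]
and the other charts are symmetric. Let $Z\subset E'$ be the locus where
$\sum x_i^{n+2}=0$. The equation shows that $Y-Z$ is smooth, and that $E'-Z$
is a simple normal crossing divisor in it. By \cite[10.45]{Kollar13} there is
a resolution $S\to Y$, an isomorphism over $Y-Z$, such that the reduced
preimage $E$ of $E'$ is a simple normal crossing divisor.

The coordinate points $p_j=\bigcap_{i\ne j}H_i$ do not lie in $Z$, so each
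gives an $(n-1)$-simplex of $\Delta$. The codimension one faces of $p_j$ are
the strict transforms of the lines joining $p_j$ to the points $p_l$,
$l\ne j$. Hence $\sum_j(-1)^jp_j$ is a cycle, exactly as in the boundary of
an $n$-simplex. It is not a boundary, because $\dim\Delta=n-1$.
\end{proof}

\begin{prop}\label{prop:cusp}
For $n\ge2$, the map $\sigma:K_{-n}(U_n)\to\cH^{n-1}(k[U_n])$ is nonzero.
\end{prop}

\begin{proof}
Write $U=U_n$, and let $S$ and $E$ be as in Lemma \ref{lem:dual}. For a
presheaf of spectra $F$, put $LF=\holim_I F(E_I)$. Let $\Phi F$ be the fiber
of $F(U)\to F(S)$, and let $\Psi F$ be the fiber of $F(o)\to LF$. The
inclusions $o\to U$ and $E_I\to S$ induce a map $\Phi F\to\Psi F$, natural
in $F$.

We claim that $\pi_{-n}\Phi K\to\pi_{-n}\Psi K$ is an isomorphism. Since $KH$
satisfies $cdh$ descent \cite{Haesemeyer}, we have $KH(E)\simeq L\,KH$ and
$\Phi KH\simeq\Psi KH$. The schemes $o$ and $E_I$ are smooth, so
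$\Psi K\simeq\Psi KH$. Since $S$ is smooth, the map
$\pi_{-n}\Phi K\to\pi_{-n}\Phi KH$ is identified with
$K_{-n}(U)\to KH_{-n}(U)$. This is an isomorphism by \cite[1.5]{WeibelKH},
because $U$ has dimension $n$ and is therefore $K_{-n}$-regular
\cite[0.2]{CHSW}. The claim follows.

The spectra $K(o)$ and $\bbO(o)$ have no negative homotopy groups, so
$\pi_{-n}\Psi F\cong\pi_{1-n}LF$ for $F=K$ and for $F=\bbO$. Moreover
$L\bbO\simeq\bbO(E)$, by the usual resolution of $\cO_E$ by the sheaves
$\cO_{E_I}$. We obtain the left square of the commutative diagram
\[
\begin{CD}
K_{-n}(U) @>{\cong}>> \pi_{1-n}LK @<<< H^{n-1}(\Delta,\Z)\\
@V{\sigma}VV @VV{\tr}V @VVV\\
H^{n-1}(S,\cO_S) @>>> H^{n-1}(E,\cO_E) @<{\iota}<< H^{n-1}(\Delta,k).
\end{CD}
\]

The right square comes from the maps from the $E_I$ to their finite schemes
of components $\pi_0(E_I)$. Indeed, $\holim_I F(\pi_0(E_I))$ is the cohomology
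of $\Delta$ with coefficients in the spectrum $F(\Spec k)$. That spectrum is
connective and $\dim\Delta=n-1$, so $\pi_{1-n}$ of this limit is
$H^{n-1}(\Delta,\pi_0F(\Spec k))$.

The right vertical map is induced by $\Z\to k$, and is nonzero by Lemma
\ref{lem:dual}. The map $\iota$ is injective; this is a standard fact about
projective normal crossing varieties \cite{Friedman}. To see it, extend
scalars to $\C$. Then $\iota$ is the composite
\[
W_0H^{n-1}(E,\C)\subseteq H^{n-1}(E,\C)\to H^{n-1}(E,\C)/F^1,
\]
and $W_0\cap F^1=0$. Thus the middle vertical map is nonzero, and so is
$\sigma$.
\end{proof}

\section{Invariants of $GL_r$}\label{sec:inv}

In this section $G=GL_r$, and all actions on algebras are rational. Boutot's
theorem \cite{Boutot} says that if $G$ acts on a smooth affine variety $X$,
then $\Spec k[X]^G$ has rational singularities. We combine it with the
familiar device of passing to the semistable locus of an equivariant
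resolution.

\begin{lem}\label{lem:GIT}
Let $G$ act on a finitely generated domain $B$, and put $A=B^G$. Suppose that
$B[1/f]$ is smooth for some nonzero $f\in A$. Then $\cH^*(A)\to\cH^*(B)$ is
injective.
\end{lem}

\begin{proof}
Put $X=\Spec B$ and $Y=\Spec A$; the algebra $A$ is finitely generated by
Hilbert's theorem. The canonical resolution $T\to X$ is a sequence of
blow-ups with $G$-stable centers lying over the singular locus \cite{BM}, and
$G$ acts on $T$. Hence there is a $G$-stable effective divisor $D$ on $T$,
supported over $\{f=0\}$, such that $\cO_T(-D)$ is ample. The graded domain
\[
C=\bigoplus\nolimits_{m\ge0}H^0(T,\cO_T(-mD))
\]
is finitely generated, $G$ acts on it, and $T=\Proj C$.

Set $Y'=\Proj C^G$. The ring $C^G$ is finitely generated, and $C_0^G$ is
finite over $A$ because $C_0$ is finite over $B$. So $Y'$ is projective over
$Y$. We have $C[1/f]=B[1/f][s]$ with $s$ invariant of degree one, so
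$C^G[1/f]=A[1/f][s]$. Therefore $Y'\to Y$ is birational.

Let $T^{ss}\subseteq T$ be the union of the affine open sets $\{h\ne0\}$, for
homogeneous $h\in C^G$ of positive degree. There is an affine morphism
$\psi:T^{ss}\to Y'$ with $\cO_{Y'}=(\psi_*\cO_{T^{ss}})^G$. The Reynolds
operator makes $\cO_{Y'}$ a direct summand of $\psi_*\cO_{T^{ss}}$, so
\begin{equation}\label{reynolds}
\psi^*:H^*(Y',\cO)\to H^*(T^{ss},\cO)\quad\text{is injective.}
\end{equation}
Since $T^{ss}$ is smooth, $Y'$ has rational singularities by Boutot's
theorem.

Choose a resolution $S\to Y'$; it is also a resolution of $Y$. Choose a
resolution $T'\to T$ such that the rational map from $T'$ to $S$ is a
morphism, and let $T''\subseteq T'$ be the preimage of $T^{ss}$. The two maps
$T''\to S\to Y'$ and $T''\to T^{ss}\to Y'$ agree generically, so they are
equal. We obtain a commutative diagram
\[
\begin{CD}
H^*(Y',\cO) @>{\psi^*}>> H^*(T^{ss},\cO)\\
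@V{\cong}VV @VV{\cong}V\\
H^*(S,\cO) @>>> H^*(T'',\cO).
\end{CD}
\]
The bottom map is injective by \eqref{reynolds}, and it factors through
$H^*(T',\cO)$. By Lemma \ref{lem:H}(a), the map
$H^*(S,\cO)\to H^*(T',\cO)$ is $\cH^*(A)\to\cH^*(B)$.
\end{proof}

The rings to which we apply this need not be finitely generated, so we need
the following extension.

\begin{prop}\label{prop:GIT}
Let $G$ act on any domain $B$, and put $A=B^G$. Suppose that $B[1/f]$ is
smooth of finite type over $k$, for some nonzero $f\in A$. Then
$\cH^*(A)\to\cH^*(B)$ is injective.
\end{prop}

\begin{proof}
The ring $B$ is the directed union of its finitely generated $G$-stable
subalgebras $B'$ which contain $f$ and satisfy $B'[1/f]=B[1/f]$. Then $A$ is
the directed union of the rings $(B')^G$. Lemma \ref{lem:GIT} applies to each
$B'$, and we conclude by Lemma \ref{lem:H}(b).
\end{proof}

\section{Frame bundles and free kernels}\label{sec:tower}

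We say that a ring $B$ has \emph{free kernels} if the kernel of every map
$B^a\to B^b$, with $a$ and $b$ finite, is free of finite rank. Every finitely
presented module over such a ring has a resolution of length at most $2$ by
finitely generated free modules. So $B$ is regular coherent, of weak
dimension at most $2$. The property passes to localizations, by clearing
denominators.

Here is the basic step.

\begin{lem}\label{lem:step}
Let $W$ be a smooth quasi-affine variety, let $A=H^0(W,\cO)$, and let
$\varphi$ be a $b\times a$ matrix over $A$. There is a smooth quasi-affine
variety $P$, with a flat dominant morphism $P\to W$, such that:
\begin{enumerate}
\item[a)] there is an exact sequence of sheaves
$0\to\cO_P^r\to\cO_P^a\xrightarrow{\ \varphi\ }\cO_P^b$;
\item[b)] $A$ is an $A$-module summand of $B=H^0(P,\cO)$;
\item[c)] $\cH^*(A)\to\cH^*(B)$ is injective.
\end{enumerate}
\end{lem}

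\begin{proof}
The kernel $\cM$ of $\varphi:\cO_W^a\to\cO_W^b$ is coherent and torsion-free.
It is therefore locally free, say of rank $r$, on an open set $W^\circ$ whose
complement has codimension at least $2$. Let $P\to W^\circ$ be its frame
bundle, a torsor under $G=GL_r$. Then $P$ is a smooth variety, and it is
quasi-affine because it is affine over $W^\circ$. The map $P\to W$ is flat
and trivializes $\cM$, which gives (a).

The group $G$ acts rationally on $B$. Since $W$ is normal,
\[
B^G=H^0(W^\circ,\cO)=A,
\]
and the Reynolds operator gives (b).

As $W$ is quasi-affine, there is a nonzero $f\in A$ such that
$W_f=\{f\ne0\}$ is affine and contained in $W^\circ$. The preimage $P_f$ of
$W_f$ is then a smooth affine variety, with coordinate ring $B[1/f]$. So (c)
follows from Proposition \ref{prop:GIT}.
\end{proof}

Theorem \ref{embed} is the case of the next result in which $A_1=A$ and
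$A_m=k$ for $m>1$.

\begin{thm}\label{thm:tower}
Let $A_1,A_2,\dots$ be finitely generated normal domains. There is a
countable domain $B$ with free kernels, together with compatible injections
\[
A_1\otimes\dots\otimes A_m\to B\qquad(m\ge1),
\]
each of which splits as a map of modules and induces an injection on
$\cH^*$.
\end{thm}

\begin{proof}
We construct a tower of smooth quasi-affine varieties
\[
\Spec k=W_0\leftarrow W_1\leftarrow W_2\leftarrow\cdots
\]
with flat dominant transition maps. Each ring $B_i=H^0(W_i,\cO)$ is countable,
being contained in the function field of $W_i$. Once $W_i$ has been defined,
we list the matrices over $B_i$ as $\varphi_{i,1},\varphi_{i,2},\dots$. Fix in
advance a sequence of pairs $(i(m),j(m))$, $m\ge1$, which runs through all
pairs with $i\ge0$ and $j\ge1$, and which satisfies $i(m)<2m$.

Suppose that $W_{2m-2}$ has been defined. Let $W_{2m-1}$ be its product with
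the smooth locus of $\Spec A_m$. Since $A_m$ is normal,
\begin{equation}\label{oddstep}
B_{2m-1}=B_{2m-2}\otimes A_m .
\end{equation}
Let $W_{2m}$ be the variety given by Lemma \ref{lem:step}, applied to
$W_{2m-1}$ and to the matrix $\varphi_{i(m),j(m)}$, regarded as a matrix over
$B_{2m-1}$. Finally, put $B=\bigcup B_i$.

To see that $B$ has free kernels, let $\varphi$ be a matrix over $B$. It
equals $\varphi_{i(m),j(m)}$ for some $m$, so there is an exact sequence
$0\to\cO^r\to\cO^a\xrightarrow{\varphi}\cO^b$ on $W_{2m}$. By flatness, it
remains exact on $W_i$ for every $i\ge2m$. Taking global sections is left
exact, so
\[
0\to B_i^r\to B_i^a\xrightarrow{\ \varphi\ }B_i^b
\]
is exact for every $i\ge 2m$. In the limit, the kernel of $\varphi$ over $B$
is $B^r$.

Call an inclusion of domains \emph{good} if it splits as a map of modules and
is injective on $\cH^*$. Good inclusions are closed under composition. By
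Lemma \ref{lem:H}(c), they are also closed under tensoring with a domain. The
inclusion $k\subseteq A_m$ is good, so $B_{2m-2}\subseteq B_{2m-1}$ is good by
\eqref{oddstep}. The inclusion $B_{2m-1}\subseteq B_{2m}$ is good by Lemma
\ref{lem:step}.

It follows that each inclusion $B_i\subseteq B$ is good: the composites of
the chosen retractions are compatible, and Lemma \ref{lem:H}(b) applies.
Finally, \eqref{oddstep} and induction on $m$ show that
$A_1\otimes\dots\otimes A_m\subseteq B_{2m-1}$ is good.
\end{proof}

\begin{subremark}
A finitely generated direct summand of a smooth $k$-algebra has rational
singularities \cite{Boutot}. Theorem \ref{thm:tower} shows that a direct
summand of a regular coherent ring can have any normal singularity at all.
\end{subremark}

\section{The $K$-theory of $R$}\label{sec:R}

\begin{proof}[Proof of Theorem \ref{main}]
List the coordinate rings of the varieties $V_q$ $(q\ge1)$ and $U_n$
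$(n\ge2)$ of Section \ref{sec:hyp} as $A_1,A_2,\dots$. Using Propositions
\ref{prop:cone} and \ref{prop:cusp}, choose a nonzero class
$\xi_m\in\cH^*(A_m)$ for each $m$, as follows. If $A_m=k[V_q]$, take it of
degree $q$ and in the image of $\rho$. If $A_m=k[U_n]$, take it of degree
$n-1$ and in the image of $\sigma$.

Let $B$ be given by Theorem \ref{thm:tower}, and write $\xi_m$ also for the
image of $\xi_m$ in $\cH^*(B)$. Each product $\xi_1\cdots\xi_m$ is nonzero,
being the image of the nonzero element $\xi_1\otimes\dots\otimes\xi_m$ of
$\cH^*(A_1\otimes\dots\otimes A_m)$.

Let $J_m\subset B$ be the annihilator of $\xi_m$. The ideal $J_1+\dots+J_m$
kills $\xi_1\cdots\xi_m$, so it is proper. Hence there is a maximal ideal
$\fm$ of $B$ containing every $J_m$. We set $R=B_\fm$.

This is a countable local domain with free kernels, which proves (a). By
Lemma \ref{lem:H}(d) and the choice of $\fm$, every $\xi_m$ is nonzero in
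$\cH^*(R)$. Parts (b) and (c) now follow from Corollary \ref{cor:detect}.
\end{proof}

\begin{rem}\label{rem:known}
For the reader's convenience we recall why \eqref{known} holds for a regular
coherent ring $R$. Let $\cN$ be the category of perfect complexes over $R[t]$
which become acyclic when $t$ is inverted. The fundamental theorem gives
$K_j(\cN)\cong K_j(R)\oplus NK_{j+1}(R)$ for all $j$.

The objects of $\cN$ are the bounded complexes whose cohomology is finitely
presented over $R$ and killed by a power of $t$. So $\cN$ has a bounded
$t$-structure, and $K_{-1}(\cN)=0$ by \cite{AGH}. For $j\ge0$, the theorem of
the heart \cite{Barwick} and d\'evissage \cite{Quillen} show that
$K_j(R)\to K_j(\cN)$ is an isomorphism.
\end{rem}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
By \eqref{known} and Theorem \ref{main}(c), $NK_j(R)$ vanishes exactly when
$j\ge0$. By Theorem \ref{thm:CHWW}(b), $K_n(R)=K_n(R[t_1,\dots,t_p])$ exactly
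when $n-p\ge-1$. Since $R$ is local, $K_0(R)=\Z$. Taking $n=0$ and $p=2$, we
see that $K_0(R[t_1,t_2])$ is not generated by the free modules.
\end{proof}

The remaining entries of Table 1 follow in the same way from the formula for
$N^pK_n$ in \cite[4.2]{CHWW}. We end with the homological dimensions of $R$.

\begin{prop}\label{prop:dims}
The ring $R$ of Theorem \ref{main} has weak dimension $2$ and global
dimension $3$, and $R[t]$ is not coherent. Every coherent ring of weak
dimension at most $1$, or of global dimension at most $2$, is $K$-regular and
has no negative $K$-theory.
\end{prop}

\begin{proof}
Let $A$ be a coherent ring as in the last sentence. All polynomial rings over
$A$ are coherent; see \cite{GV} and \cite[\S7.3]{Glaz}. All polynomial and
Laurent polynomial rings over $A$ are then coherent of finite weak dimension,
and hence regular coherent. Applying \eqref{known} to them, and using the
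fundamental theorem, proves the last sentence.

So $R$ has weak dimension at least $2$ and global dimension at least $3$. Its
weak dimension is at most $2$ by Theorem \ref{main}(a). Its global dimension
is at most $3$, because the two dimensions differ by at most one for a
countable ring \cite{Jensen}.

If $R[t]$ were coherent, then $R[t,t^{-1}]$ would be regular coherent. The
group $K_{-1}(R[t,t^{-1}])$ would vanish by \eqref{known}, and so would its
summand $K_{-2}(R)$. This contradicts Theorem \ref{main}(b).
\end{proof}

\begin{rem}
Since $K$-theory commutes with filtered colimits, $R$ is not a filtered
colimit of regular noetherian rings. Thus N\'eron--Popescu desingularization
does not extend to regular coherent $\Q$-algebras.

Our argument needs characteristic zero, both for resolution of singularities
and for the Reynolds operator of $GL_r$. We do not know whether there are
commutative examples in characteristic $p$.
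\end{rem}

\end{document}
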